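\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\dch}{\widehat{d}_G}

\begin{document}

\title{Quasiconformally homogeneous domains and negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a domain in $\S^n$ homogeneous if a group of uniformly quasiconformal self-maps acts transitively on it. The problem of describing these domains goes back to Gehring and Palka. We prove that, apart from the sphere with at most two punctures, every homogeneous domain is quasiconformally equivalent to a product $X\times F$, where $X$ is a homogeneous manifold of negative curvature and $F$ is a point, a sphere, or the Poincar\'e homology sphere. No boundary regularity is assumed. Conversely, every such $X$ occurs, with $F$ any sphere of sufficiently high dimension, and in this range two of the domains are quasiconformally equivalent exactly when their factors $X$ are quasi-isometric. The classification starts from Fletcher's invariant modulus metric, for which the group acts by isometries, and the associated chain metric recovers $X$. As an application, the full isometry group of any pinched Hadamard manifold, and in particular each adjoint simple Lie group of rank one, acts uniformly quasiconformally on a sphere.
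\end{abstract}

\maketitle

\section{Introduction}

A domain in $\S^n$ on which a group of M\"obius transformations acts transitively is the whole sphere, the complement of a point, a round ball, or the complement of a round sphere of codimension at least two, see \cite{Kim70}. When the complement has at least three points, such a domain is therefore conformally equivalent to $\Hp^n$ or to a product $\Hp^l\times\S^m$ with $l\geq2$. Gehring and Palka \cite{GP76} began the study of the quasiconformal version of this list. We say that a domain $\Omega\subset\S^n$ is {\it homogeneous} if, for some $K$, a group of $K$-quasiconformal self-maps of $\Omega$ acts transitively on it. The maps are not required to extend to the boundary. Finding the list of homogeneous domains is the aim of this paper.

In the plane nothing new appears, because Sullivan \cite{Sul81} and Tukia \cite{Tuk80} proved that quasiconformal groups are quasiconformally conjugate to conformal ones. For $n\geq3$, Tukia \cite{Tuk81} found a quasiconformal group which is not isomorphic to a M\"obius group. His construction is based on the product of a snowflake curve with $\R^{n-2}$, and it leads to homogeneous domains outside the M\"obius list, modelled on solvable groups with abelian nilradical. Later work has mostly concerned discrete groups, for example \cite{Mar86,FS87} and the questions in \cite[Section 12]{Kap08}, or the much weaker condition that a family of $K$-quasiconformal maps be transitive, for example \cite{MNP98}. To our knowledge, no description of the homogeneous domains has been given in any dimension $n\geq3$.

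Our starting point is a recent idea of Fletcher \cite{Fle26}. To prove a Denjoy-Wolff theorem for uniformly quasiregular maps, he builds a modulus metric $d_G$ from an invariant conformal structure $G$, so that a bound on dilatation turns into exact non-expansion. He then passes to a chain metric to obtain a usable large-scale geometry. For a transitive group, the first step places the group inside the isometry group of a proper metric space, and the second produces the invariant which separates the domains in our list.

A {\it Heintze group} is a simply connected solvable Lie group of dimension at least two with a left-invariant metric of negative sectional curvature. By \cite{Hei74}, these are exactly the homogeneous manifolds of negative curvature. Our first main result says that they take over the role of $\Hp^l$.

\begin{theorem}[Classification Theorem]
\label{thm:class}
Let $n\geq2$ and let $\Omega\subset\S^n$ be a homogeneous domain whose complement has at least three points.
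\begin{enumerate}[(a)]
\item The domain $\Omega$ is quasiconformally equivalent to a Riemannian product $X\times F$, where $X$ is a Heintze group and $F$ is a point, a round sphere $\S^m$ with $m\geq1$, or the Poincar\'e homology sphere.
\item In any such representation, $X$ is quasi-isometric to $\Omega$ with the chain metric of Section \ref{ss:modulus}. In particular, the quasi-isometry class of $X$ depends only on the quasiconformal class of $\Omega$.
\end{enumerate}
\end{theorem}

One might expect most Heintze groups to be excluded, since the boundary of $X$ usually carries a non-Euclidean geometry, such as the sub-Riemannian geometry of the Heisenberg group. Our second main result shows that none is excluded. Homogeneity of $X$ plays no part in it. By a {\it pinched Hadamard manifold} we mean a complete simply connected Riemannian manifold of dimension at least two whose sectional curvatures lie between two negative constants.

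\begin{theorem}[Realization Theorem]
\label{thm:real}
Let $X$ be a pinched Hadamard manifold of dimension $l$. There is $m_0$ such that for every $m\geq m_0$, with $n=l+m$, there are a compact set $\Lambda\subset\S^n$ homeomorphic to $\S^{l-1}$ and a quasiconformal homeomorphism
\[ \Psi:X\times\S^m\to\S^n\setminus\Lambda .\]
After conjugation by $\Psi$, the orientation-preserving elements of $\Isom(X)\times O(m+1)$ extend to a quasiconformal group of $\S^n$, and further to a quasiconformal group of the ball bounded by $\S^n$.
\end{theorem}

If $X$ is a Heintze group, then $X\times SO(m+1)$ is transitive on $X\times\S^m$, so $\S^n\setminus\Lambda$ is homogeneous. The two theorems together show that, up to quasi-isometry of the chain metric, the homogeneous domains whose complement has at least three points are precisely the Heintze groups. When the sphere factor is large, the invariant in Theorem \ref{thm:class}~(b) is complete.

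\begin{theorem}
\label{thm:complete}
Let $X$ and $X'$ be Heintze groups of dimension $l$, let $m\geq l-1$, and suppose that $X\times\S^m$ is quasiconformally equivalent to a domain $\Omega\subset\S^{l+m}$. Then $X'\times\S^m$ is quasiconformally equivalent to $\Omega$ if and only if $X'$ is quasi-isometric to $X$.
\end{theorem}

Two points are left undecided. We do not determine the small values of $m$ for which a given $X$ occurs, although Section 7 gives a lower bound. We also do not know whether the Poincar\'e sphere occurs. Excluding it would settle the quasisymmetric double suspension problem, as we explain in Section 8.

Theorem \ref{thm:real} also supplies quasiconformal Lie groups which are far from the solvable examples of Tukia.

\begin{corollary}
\label{cor:groups}
The isometry group of any pinched Hadamard manifold acts faithfully and continuously on some sphere as a quasiconformal group. This applies to every connected simple Lie group of real rank one with trivial centre.
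\end{corollary}

The tool behind Theorems \ref{thm:real} and \ref{thm:complete} is Proposition \ref{prop:stable}, which may be useful elsewhere: quasi-isometric pinched Hadamard manifolds become bi-Lipschitz equivalent after multiplication by closed balls. It is a metric analogue of Mazur's stable equivalence theorem \cite{Maz61}, with an elementary proof. We apply it to the convex set provided by the embedding theorem of Bonk and Schramm \cite{BS00}. In the other direction, Theorem \ref{thm:class} relies on the work of Pansu, Tessera and Cornulier \cite{Pan07,Tes09,CT11} on the $L^p$-cohomology of Lie groups.

Section 2 recalls the results we need. In Section 3 we use the invariant modulus metric to identify a homogeneous domain with a homogeneous Riemannian manifold, and in Section 4 we prove Theorem \ref{thm:class}. The stable equivalence is constructed in Section 5, and Theorems \ref{thm:real} and \ref{thm:complete} are deduced from it in Section 6. We give examples in Section 7 and open questions in Section 8.

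\section{Preliminaries}

\subsection{Quasiconformal maps and groups}
\label{ss:qc}

Quasiconformal maps preserve orientation, and a {\it quasiconformal group} is a group of $K$-quasiconformal homeomorphisms for a fixed $K$. We write $\sigma$ for the spherical metric and $D^k$ for the closed unit ball in $\R^k$. We use the following standard facts, for which see \cite[Sections 17, 19, 21, 35 and 37]{Vai71} and \cite{Mos68}.
\begin{enumerate}[(Q1)]
\item A family of $K$-quasiconformal embeddings of a domain into $\S^n$ is equicontinuous if each member omits two points whose distance is bounded below. A locally uniform limit of $K$-quasiconformal embeddings is constant or a $K$-quasiconformal embedding.
\item Isolated boundary points are removable for quasiconformal embeddings.
\item A $K$-quasiconformal self-map of a half-space in $\R^{n+1}$, $n\geq2$, extends to a homeomorphism of its closure in $\S^{n+1}$. The boundary map is $K'$-quasiconformal, where $K'$ depends only on $n$ and $K$.
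\end{enumerate}
Tukia \cite[Theorem F]{Tuk86} proved that a countable quasiconformal group of a domain preserves a bounded measurable conformal structure $G$, that is, $g^*G=G$ almost everywhere for every $g$ in the group.

\subsection{The invariant modulus metric}
\label{ss:modulus}

Let $\Omega\subset\R^n$ be a domain whose boundary has positive capacity, and let $G$ be a bounded measurable conformal structure on $\Omega$. Write $M_G$ for the $n$-modulus of path families with lengths measured by $G$. Following \cite{Fle26}, let $d_G(x,y)$ be the infimum, over continua $C\subset\Omega$ containing $x$ and $y$, of the $M_G$-modulus of the paths joining $C$ to $\partial\Omega$ in $\Omega$. For the standard structure this is the classical modulus metric $\mu_\Omega$, which a $K$-quasiconformal self-map distorts by at most the factor $K$.

\begin{theorem}[Theorem 1.1 and Section 4, \cite{Fle26}]
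\label{thm:fle}
The function $d_G$ is a metric, and is bi-Lipschitz equivalent to $\mu_\Omega$. Every quasiconformal homeomorphism $g$ of $\Omega$ onto itself with $g^*G=G$ is an isometry of $d_G$.
\end{theorem}

The {\it chain metric} of \cite[Section 6]{Fle26}, in its plain form and with steps of size at most one, is
\[ \dch(x,y)=\inf\Big\{\sum_i d_G(z_i,z_{i+1}) : z_0=x,\ z_k=y,\ d_G(z_i,z_{i+1})\leq1\Big\}.\]

A closed set with at least two points is {\it uniformly perfect} if the round rings which separate it have bounded moduli. If $\S^n\setminus\Omega$ is uniformly perfect, then $\partial\Omega$ has positive capacity, and by \cite[Theorem 4.4]{JV96} and \cite[Theorem 2.27]{Vuo87} there is $a>0$ with
\begin{equation}
\label{eq:lower}
d_G(x,y)\geq a\log\left(1+\frac{\sigma(x,y)}{\min\{\sigma(x,\partial\Omega),\sigma(y,\partial\Omega)\}}\right).
\end{equation}
Since also $\mu_\Omega\leq\mu_B$ on every ball $B\subset\Omega$, the metric $d_G$ then induces the usual topology, and its closed balls are compact.

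\subsection{Negative curvature}

We scale pinched Hadamard manifolds to have curvature at most $-1$. They are then CAT$(-1)$ spaces. We freely use convexity of the distance function, nearest-point projection to closed convex sets, and the Morse Lemma, see \cite{BH99}. Two further results are needed.

\begin{theorem}
\label{thm:neg}
Let $X$ and $X'$ be pinched Hadamard manifolds.
\begin{enumerate}[(a)]
\item {\rm(\cite[Theorem 1.1]{BS00})} For some $k$, the manifold $X$ is roughly similar, and hence quasi-isometric, to a convex subset of $\Hp^k$.
\item {\rm(\cite[Proposition 2.4]{BH21})} If $f:X\to X'$ satisfies $d(f(y),f(y'))\leq c\,d(y,y')+c$ for some $c$, then $f$ lies at bounded distance from a Lipschitz map.
\end{enumerate}
\end{theorem}

Part~(a) is proved in \cite{BS00} for Gromov hyperbolic geodesic spaces with bounded growth at some scale. Volume comparison shows that $X$ is such a space.

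\subsection{Lie groups and $L^p$-cohomology}

A Riemannian manifold $M$ has {\it non-zero first reduced $L^p$-cohomology} if there is $u\in W^{1,p}_{\rm loc}(M)$ such that $du$ lies in $L^p$, but not in the $L^p$-closure of $\{d\phi:\phi\in C_c^\infty(M)\}$. When $p=\dim M$, this property is quasiconformally invariant.

\begin{theorem}[\cite{Pan07,Tes09,CT11}]
\label{thm:ct}
Let a connected Lie group $L$ act properly, transitively and isometrically on a Riemannian manifold $M$. If $M$ has non-zero first reduced $L^p$-cohomology for some $1<p<\infty$, then $L$ is non-elementary Gromov hyperbolic. Such a group either has a closed cocompact Heintze subgroup, or has a compact normal subgroup whose quotient is a simple Lie group of real rank one with trivial centre.
\end{theorem}

See also \cite{CCMT15} for the last statement. In the second case, the factor $AN$ of an Iwasawa decomposition lifts isomorphically to $L$. So $L$ has a closed cocompact Heintze subgroup in both cases.

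We also quote two classical theorems on transitive actions.

\begin{theorem}
\label{thm:classical}
\begin{enumerate}[(a)]
\item {\rm(\cite[Chapter VI]{MZ55})} A second countable locally compact group which acts continuously, faithfully and transitively on a connected manifold is a Lie group.
\item {\rm(\cite{Bre61}, see also \cite{Oni94})} A homogeneous space of a compact connected Lie group which is an integral homology $m$-sphere, $m\geq1$, is diffeomorphic to $\S^m$ or to the Poincar\'e homology sphere.
\end{enumerate}
\end{theorem}

\section{Homogeneous domains as homogeneous manifolds}

In this section and the next, $\Gamma$ is a group of $K$-quasiconformal maps acting transitively on $\Omega$, and $E=\S^n\setminus\Omega$ has at least three points. We may assume that $\infty\in E$. The first lemma makes the modulus metric available. Planar results of this kind appear in \cite{MNP98}.

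\begin{lemma}
\label{lem:perfect}
The set $E$ is uniformly perfect.
\end{lemma}

\begin{proof}
If not, there are M\"obius maps $T_j$ such that $T_j(\Omega)$ contains the ring $\{1/j<|x|<j\}$, while $T_j(E)$ meets both components of its complement. Fix $x_0\in\Omega$ and choose $g_j\in\Gamma$ so that $f_j=g_j\circ T_j^{-1}$ sends $e_1$ to $x_0$. The maps $f_j$ omit $E$. By (Q1), a subsequence converges locally uniformly on $\R^n\setminus\{0\}$ to a map $f$.

The inverses $f_j^{-1}:\Omega\to\S^n$ omit a point near $0$ and a point near $\infty$, so they are equicontinuous at $x_0$. They send $x_0$ to $e_1$ and $f_j(-e_1)$ to $-e_1$, and therefore $f(-e_1)\neq x_0=f(e_1)$. Thus $f$ is a quasiconformal embedding. Each of its values is attained by $f_j$ for large $j$, so $f$ omits $E$. By (Q2), $f$ extends to a homeomorphism of $\S^n$, so it omits only two points. This is a contradiction.
\end{proof}

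\begin{proposition}
\label{prop:lie}
There are a bounded measurable conformal structure $G$ on $\Omega$ and a connected Lie group $L$ which acts properly and transitively on $\Omega$ by $K$-quasiconformal isometries of $d_G$.
\end{proposition}

\begin{proof}
Choose a countable subgroup of $\Gamma$ which is dense for locally uniform convergence, and let $G$ be a structure which it preserves. By Theorem \ref{thm:fle} this subgroup acts by isometries of $d_G$. Since $d_G$ is continuous, so does $\Gamma$.

By Lemma \ref{lem:perfect} and \eqref{eq:lower}, the space $(\Omega,d_G)$ is proper. Its isometry group is therefore locally compact and second countable, and acts properly. The closure of $\Gamma$ in this group consists of $K$-quasiconformal maps by (Q1), and it is a Lie group by Theorem \ref{thm:classical}~(a). Let $L$ be its identity component. The orbits of $L$ are open and $\Omega$ is connected, so $L$ is transitive.
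\end{proof}

Let $Q_0\subset L$ be the stabilizer of a point $x_0$. It is compact, so $M=L/Q_0$ carries an $L$-invariant Riemannian metric. Let $h:\Omega\to M$ be the equivariant homeomorphism with $h(x_0)=Q_0$, and orient $M$ so that $h$ preserves orientation. The smooth structure of $M$ comes from the group, and at this stage has no visible relation to that of $\Omega$. We compare the two by averaging over $L$.

\begin{proposition}
\label{prop:hqc}
The homeomorphism $h:\Omega\to M$ is quasiconformal.
\end{proposition}

\begin{proof}
{\it Step 1: Sobolev regularity.} For $\phi\in C_c^\infty(\Omega)$ and $\kappa\in C_c^\infty(L)$, put
\[ \phi_\kappa(x)=\int_L\kappa(g)\,\phi(g^{-1}x)\,dg ,\]
where $dg$ is left Haar measure. Since $\phi_\kappa(bx_0)=\int_L\kappa(bg)\phi(g^{-1}x_0)\,dg$ for $b\in L$, the function $\phi_\kappa\circ h^{-1}$ is smooth on $M$. The functions $\phi\circ g^{-1}$ with $g$ in the support of $\kappa$ are supported in a fixed compact set, and are bounded in $W^{1,n}(\Omega)$ by quasiconformality. Riemann sums for the integral are thus bounded in $W^{1,n}(\Omega)$ and converge uniformly. Hence $\phi_\kappa\in W^{1,n}(\Omega)$.

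The family of all the functions $\phi_\kappa\circ h^{-1}$ is $L$-invariant. It separates points, as we see by letting $\kappa$ run through an approximate identity. The common kernel of their differentials is an invariant, and therefore smooth, subbundle of $TM$. If it were non-zero, all the functions would be constant along a non-constant integral curve of a local section, which is impossible. So near each point of $M$, some $n$ of these functions form a smooth chart. It follows that $h\in W^{1,n}_{\rm loc}(\Omega,M)$.

{\it Step 2: bounded dilatation.} A sense-preserving homeomorphism in $W^{1,n}_{\rm loc}$ is differentiable almost everywhere, has non-negative Jacobian, and maps null sets to null sets, see \cite{HK14}. By the area formula, there are a Borel set $A$ of positive measure and $c<\infty$ such that $Dh$ is invertible, with linear dilatation at most $c$, on $A$. Each $g\in L$ is $K$-quasiconformal on $\Omega$ and isometric on $M$. The identity $h\circ g=g\circ h$ shows that $Dh$ is invertible, with linear dilatation at most $c'=c'(c,n,K)$, almost everywhere on $gA$.

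Lebesgue measure on $\Omega$ is quasi-invariant under $L$, and all quasi-invariant Radon measures on $L/Q_0$ have the same null sets. Consequently the sets $gA$, for $g$ in a countable dense subset of $L$, cover almost all of $\Omega$. The bound $c'$ thus holds almost everywhere, and $h$ is quasiconformal.
\end{proof}

\section{The Classification Theorem}

We keep the notation of Section 3. The next lemma is the source of negative curvature.

\begin{lemma}
\label{lem:cohom}
The domain $\Omega$, and hence $M$, has non-zero first reduced $L^n$-cohomology.
\end{lemma}

\begin{proof}
We work in the spherical metric. Let $u_1,\ldots,u_{n+1}$ be the coordinate functions of $\S^n\subset\R^{n+1}$, and suppose that each $du_i$ is a limit in $L^n(\Omega)$ of differentials of functions in $C_c^\infty(\Omega)$. As $E$ has positive capacity, the Poincar\'e inequality $\|\phi\|_n\leq C\|d\phi\|_n$ holds for $\phi\in C_c^\infty(\Omega)$. The approximating functions therefore converge in $W^{1,n}$, and $u_i-c_i\in W^{1,n}_0(\Omega)$ for some $c=(c_1,\ldots,c_{n+1})\in\R^{n+1}$.

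The set $\partial\Omega\setminus\{c\}$ has positive capacity. By countable subadditivity, there is a spherical ball $B$ with $c\notin\overline B$ such that $\partial\Omega$ contains a compact subset $E'\subset B$ of positive capacity. Choose smooth functions $\zeta_i$ on $\S^n$ so that $v=\sum_i\zeta_i(u_i-c_i)$ equals $1$ on $B$. Then $v\in W^{1,n}_0(\Omega)$, so there are $v_j\in C_c^\infty(\Omega)$ converging to $v\,\mathbf{1}_\Omega$ in $W^{1,n}(\S^n)$.

On $B$ the limit is $\mathbf{1}_\Omega$. A Sobolev function on a ball which takes only the values $0$ and $1$ is constant, and $B$ meets $\Omega$. Thus $1-v_j\to0$ in $W^{1,n}(B)$. But $1-v_j=1$ near $E'$, so multiplication by a fixed cut-off function shows that $E'$ has capacity zero. This is a contradiction. The claim for $M$ follows from Proposition \ref{prop:hqc}.
\end{proof}

\begin{proposition}
\label{prop:product}
There are a closed Heintze subgroup $X\subset L$, a homogeneous space $F$ of a compact connected Lie group, and an $X$-equivariant quasiconformal homeomorphism $\iota:X\times F\to\Omega$.
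\end{proposition}

\begin{proof}
By Lemma \ref{lem:cohom} and Theorem \ref{thm:ct}, $L$ has a closed cocompact Heintze subgroup $X$. Let $Q\supset Q_0$ be a maximal compact subgroup of $L$. Then $Q$ is connected and $L/Q$ is contractible. The group $X$ is contractible and has no non-trivial compact subgroup, so it acts freely, properly and cocompactly on $L/Q$. The quotient is a contractible closed manifold, that is, a point. Hence multiplication $X\times Q\to L$ is a diffeomorphism.

With $F=Q/Q_0$, we obtain an $X$-equivariant diffeomorphism $X\times F\to M$. It is bi-Lipschitz, because $X$ acts isometrically and cocompactly on both sides. Composing with $h^{-1}$ gives $\iota$.
\end{proof}

The invariant metric forces the fibres of this product to shrink near $\partial\Omega$, and this restricts their topology.

\begin{lemma}
\label{lem:sphere}
If $m=\dim F\geq1$, then $F$ is an integral homology sphere.
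\end{lemma}

\begin{proof}
Put $l=\dim X$, so that $n=l+m$. The manifold $F$ is closed, connected and orientable, so we need $H_i(F)=0$ for $1\leq i<m$. The fibres $F_x=\iota(\{x\}\times F)$ all have the same $d_G$-diameter, since $X$ permutes them transitively by isometries. As $x\to\infty$ in $X$, they leave every compact subset of $\Omega$. By \eqref{eq:lower}, their spherical diameters tend to $0$.

Fix $o\in X$ and $f_0\in F$, and let $B_t$ be the closed ball of radius $t$ about $o$. Choose $t$ so large that, for every $x\in\partial B_t$, the fibre $F_x$ lies in a spherical ball about $\iota(x,f_0)$ which has radius less than $1$ and is disjoint from $F_o$. Let $Z$ be obtained from $B_{t+1}\times F$ by collapsing $\{x\}\times F$ to a point for each $x\in\partial B_{t+1}$. Define $\iota':Z\to\S^n$ to be $\iota$ on $B_t\times F$. Along the radial segment from $x\in\partial B_t$ to $\partial B_{t+1}$, let it move each $\iota(x,f)$ to $\iota(x,f_0)$ on the shortest great-circle arc. This map is continuous, and the preimage of $F_o$ is $Y=\{o\}\times F$.

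By excision, $\iota'$ induces an isomorphism
\[ H_i(F)\cong H_{l+i}(Z,Z\setminus Y)\longrightarrow H_{l+i}(\S^n,\S^n\setminus F_o).\]
The space $Z\setminus Y$ deformation retracts to $\partial B_{t+1}\cong\S^{l-1}$. So for $i\geq1$ the map $H_{l+i}(Z)\to H_{l+i}(Z,Z\setminus Y)$ is onto. Its composition with the isomorphism above factors through $H_{l+i}(\S^n)$, which vanishes for $i<m$. Hence $H_i(F)=0$.
\end{proof}

It remains to recover $X$ from the chain metric.

\begin{lemma}
\label{lem:chain}
Let $X'$ be a Heintze group and $F'$ a closed connected Riemannian manifold. Then every quasiconformal homeomorphism $f:X'\times F'\to\Omega$ is a quasi-isometry onto $(\Omega,\dch)$.
\end{lemma}

\begin{proof}
Write $d$ for the Riemannian distance on $X'\times F'$, and put $\delta(p,q)=d_G(f(p),f(q))$. The conjugates by $f$ of the left translations form a quasiconformal group of $\Omega$. Since $d_G$ is comparable to $\mu_\Omega$, there is $C$ with $\delta(gp,gq)\leq C\delta(p,q)$ for all $g\in X'$. The metric $\delta$ is continuous and proper, and any point can be translated into a fixed compact fibre. Hence there are $r,R>0$ with
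\[ d(p,q)\leq r\ \Longrightarrow\ \delta(p,q)\leq1,\qquad \delta(p,q)\leq1\ \Longrightarrow\ d(p,q)\leq R.\]
Subdividing a geodesic gives $\dch(f(p),f(q))\leq d(p,q)/r+1$. Conversely, take a chain with sum $T$, and merge consecutive steps for as long as their sum is at most $1$. Two adjacent merged steps have total sum greater than $1$, so at most $2T+1$ steps remain. This gives $d(p,q)\leq R\,(2\dch(f(p),f(q))+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Part~(a) follows from Proposition \ref{prop:product}, Lemma \ref{lem:sphere} and Theorem \ref{thm:classical}~(b). Part~(b) is Lemma \ref{lem:chain}, since $X\times F$ is quasi-isometric to $X$.
\end{proof}

\section{Stable equivalence of quasi-isometric manifolds}

In this section $X$ and $X'$ are pinched Hadamard manifolds of dimensions $l$ and $k$. We let $C_0\subset X'$ be a non-empty closed convex set and put $C=\{x:d(x,C_0)\leq1\}$, which is again convex. The case $C=C_0=X'$ is allowed. Subsets of products carry the restriction of the product metric.

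\begin{proposition}
\label{prop:stable}
If $X$ is quasi-isometric to $C$, then $X\times D^k$ is bi-Lipschitz equivalent to $C\times D^l$.
\end{proposition}

We will construct a neighbourhood of the graph of the quasi-isometry in $X\times C$ whose slices in both directions are star-shaped. The next two lemmas turn such a set into a product.

\begin{lemma}
\label{lem:frame}
There is a smooth orthonormal frame $E_1,\ldots,E_l$ on $X$ with the following property. If $e(q,\xi)=\exp_q(\sum_i\xi_iE_i(q))$, then for every $R>0$ the map $(q,\xi)\mapsto(q,e(q,\xi))$ is bi-Lipschitz from $\{|\xi|\leq R\}\subset X\times\R^l$ onto $\{(q,y):d(q,y)\leq R\}$.
\end{lemma}

\begin{proof}
Transport an orthonormal frame at a point $o$ in parallel along the geodesics from $o$. Let $\gamma$ be the unit speed geodesic from $o$ to $q$, of length $T$, and let $v\in T_qX$. Let $J$ be the Jacobi field along $\gamma$ with $J(0)=0$ and $J(T)=v$. Then $\nabla_vE_i$ is the integral along $\gamma$ of the parallel transport of $\operatorname{Rm}(\gamma',J)E_i$, where $\operatorname{Rm}$ is the curvature tensor. Only the normal part of $J$ contributes, and by comparison its norm is at most $|v|\sinh s/\sinh T$ at time $s$. Since $\operatorname{Rm}$ is bounded, $\nabla E_i$ is bounded on $X$.

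The map $(q,\xi)\mapsto(q,e(q,\xi))$ is a diffeomorphism onto $X\times X$. For bounded $\xi$, the derivatives of $e$ are values of Jacobi fields with bounded initial data, so they are bounded. The derivative in $\xi$ has an inverse of norm at most $1$. So the map and its inverse have bounded derivatives for $|\xi|\leq R+1$. This gives the Lipschitz bounds at small distances, and the bound on $\xi$ gives them at large distances.
\end{proof}

We write $e'$ for the corresponding map of $X'$.

\begin{lemma}
\label{lem:star}
Let $Y$ be a metric space, and let $\mathcal{S}\subset Y\times\{\xi\in\R^j:|\xi|\leq R\}$ have non-empty closed fibres over $Y$. Suppose there is $r>0$ such that, for $(p,\xi)\in\mathcal{S}$ and $0<t\leq1$,
\begin{equation}
\label{eq:star}
d(p,p')+|\xi'-(1-t)\xi|\leq rt\quad\Longrightarrow\quad(p',\xi')\in\mathcal{S}.
\end{equation}
Then $\mathcal{S}$ is bi-Lipschitz equivalent to $Y\times D^j$.
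\end{lemma}

\begin{proof}
By \eqref{eq:star}, each fibre is star-shaped about $0$ and contains the ball of radius $r$. For a unit vector $\theta$, let $\varrho(p,\theta)\in[r,R]$ be the largest $a$ with $(p,a\theta)\in\mathcal{S}$. If $d(p,p')+R|\theta-\theta'|=rt$ with $0<t\leq1$, then \eqref{eq:star} gives $\varrho(p',\theta')\geq(1-t)\varrho(p,\theta)$. So $\varrho$ is Lipschitz, and $(p,a\theta)\mapsto(p,a\theta/\varrho(p,\theta))$ is the required map.
\end{proof}

Now assume that $X$ is quasi-isometric to $C$. We apply Theorem \ref{thm:neg}~(b), together with the nearest-point projections to $C_0$ and $C$, to a quasi-isometry and its coarse inverse. This gives $\lambda\geq1$ and $\lambda$-Lipschitz maps $\varphi:X\to C_0$ and $\psi:X'\to X$ such that
\[ d(\varphi y,\varphi y')\geq\lambda^{-1}d(y,y')-\lambda,\qquad d(\psi\varphi y,y)\leq\lambda,\qquad d(\varphi\psi x,x)\leq\lambda \]
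for $y,y'\in X$ and $x\in C$. By the Morse Lemma there is $A\geq1$ such that, for $y\in X$ and $x\in C$, the image under $\varphi$ of the geodesic $[y,\psi x]$ lies within distance $A$ of $[\varphi y,x]$. Fix $R$ so large that
\begin{equation}
\label{eq:R}
R\geq3A+1,\qquad R\geq3\lambda,\qquad 4\lambda^2e^{-(R-1-\lambda)/\lambda}\leq\tfrac14 .
\end{equation}
Let $\chi$ be the continuous function which is $0$ on $(-\infty,R]$, is $1$ on $[2R,\infty)$, and is affine in between.

The distance $d(y,\psi x)$ decreases when $y$ moves towards $\psi x$, but it need not decrease when $x$ moves towards $\varphi y$. We correct this by an average along the geodesic. For $(y,x)\in X\times X'$, put $T=d(y,\psi x)$, let $z_s$, $0\leq s\leq T$, be the unit speed geodesic from $y$ to $\psi x$, and define
\[ \Phi(y,x)=\int_0^T\chi\big(d(x,\varphi z_s)\big)\,ds .\]
Geodesics parametrized on $[0,1]$ depend on their endpoints in a Lipschitz way, so $\Phi$ is Lipschitz on each set where $T$ is bounded. For $x\in C$ we have
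\begin{equation}
\label{eq:rs}
\lambda^{-1}(T-s)-2\lambda\leq d(x,\varphi z_s)\leq\lambda(T-s)+\lambda .
\end{equation}
Put $T_0=2\lambda(R+\lambda)$. The integrand is $1$ when $T-s\geq T_0$ and is $0$ when $T-s\leq2$. In particular,
\begin{equation}
\label{eq:PhiT}
T-T_0\leq\Phi(y,x)\leq\max\{T-2,0\}\qquad(x\in C).
\end{equation}

\begin{lemma}
\label{lem:mono}
Let $(y,x)\in X\times C$ with $\Phi(y,x)\geq T_0$, and let $0<t\leq1/(5\lambda^2)$.
\begin{enumerate}[(a)]
\item If $y'\in[y,\psi x]$ is at distance $t$ from $y$, then $\Phi(y',x)=\Phi(y,x)-t$.
\item If $x'\in[x,\varphi y]$ is at distance $t$ from $x$, then $\Phi(y,x')\leq\Phi(y,x)-t/(8\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:PhiT}, $T\geq T_0+2$. In~(a) we only remove the interval $[0,t]$ from the integral, and the integrand is $1$ there.

For~(b), note that $x'\in C$ by convexity. Put $T'=d(y,\psi x')$, so that $|T-T'|\leq\lambda t\leq1/5$, and let $z'_s$ be the unit speed geodesic from $y$ to $\psi x'$. Write $r_s=d(x,\varphi z_s)$ and $r_s'=d(x',\varphi z'_s)$. Both integrands vanish for $s\geq T-1$, so
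\[ \Phi(y,x')-\Phi(y,x)=\int_0^{T-1}\big(\chi(r'_s)-\chi(r_s)\big)\,ds .\]
At $s_1=\min\{T,T'\}$ we have $d(z_{s_1},z'_{s_1})\leq2\lambda t$. Comparison with an isosceles triangle in $\Hp^2$ gives, for $s\leq T-1$,
\[ \sinh\frac{d(z_s,z'_s)}{2}\leq\frac{\sinh s}{\sinh s_1}\sinh(\lambda t)\leq2\lambda t\,e^{s-T}.\]
Therefore
\begin{equation}
\label{eq:decay}
d(\varphi z_s,\varphi z'_s)\leq4\lambda^2t\,e^{s-T}.
\end{equation}
In particular $|r'_s-r_s|\leq5\lambda^2t\leq1$, so $\chi(r'_s)=\chi(r_s)$ unless $R-1\leq r_s\leq2R+1$.

Suppose that $r_s$ lies in this interval. Then $T-s\geq(R-1-\lambda)/\lambda$ by \eqref{eq:rs}, so the right side of \eqref{eq:decay} is at most $t/4$ by \eqref{eq:R}. Some point of $[x,\varphi y]$ is within distance $A$ of $\varphi z_s$, and its distance from $x$ lies between $r_s-A\geq2$ and $r_s+A$. The distance to $\varphi z_s$ is convex along $[x,\varphi y]$, and $r_s\geq3A$, so
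\[ d(x',\varphi z_s)\leq r_s-t\,\frac{r_s-A}{r_s+A}\leq r_s-\frac t2 .\]
Hence $r'_s\leq r_s-t/4$.

We have shown that $\chi(r'_s)\leq\chi(r_s)$ for all $s$, and that $\chi(r'_s)\leq\chi(r_s)-t/(4R)$ when $R+1\leq r_s\leq2R$. The function $s\mapsto r_s$ is $\lambda$-Lipschitz, with $r_0\geq2R$ and $r_{T-1}\leq R$. It therefore takes values in $[R+1,2R]$ on a set of measure at least $(R-1)/\lambda\geq R/(2\lambda)$. Integration gives~(b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Put $\ell=T_0+1$ and
\[ \mathcal{D}=\{(y,x)\in X\times C:\Phi(y,x)\leq\ell\}.\]
By \eqref{eq:PhiT}, $\mathcal{D}$ contains all the pairs $(y,\varphi y)$ and $(\psi x,x)$ with $x\in C$, and both $d(y,\psi x)$ and $d(x,\varphi y)$ are bounded on $\mathcal{D}$.

Let $(y,x)\in\mathcal{D}$ and $0<t\leq1$. Let $y^t$ be the point a fraction $t$ of the way from $y$ to $\psi x$, and let $x^t$ be the point a fraction $t$ of the way from $x$ to $\varphi y$. We claim that
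\begin{equation}
\label{eq:inward}
\Phi(y^t,x)\leq\ell-\frac{t}{8\lambda},\qquad\Phi(y,x^t)\leq\ell-\frac{t}{8\lambda},\qquad d(x^t,C_0)\leq1-t .
\end{equation}
The last inequality follows from convexity, since $\varphi y\in C_0$. For each of the first two, let $\Delta$ be the length of the relevant segment. If $\Delta\leq1$, then $T\leq2\lambda$ along the whole segment, so $\Phi\leq2\lambda\leq T_0$ there. If $\Delta\geq1$, Lemma \ref{lem:mono} shows that $\Phi$ decreases along the segment at rate at least $1/(8\lambda)$ whenever $\Phi\geq T_0$. Its value after distance $t\Delta$ is then at most $\max\{T_0,\ell-t\Delta/(8\lambda)\}$. This proves the claim.

Now consider
\begin{align*}
\mathcal{S}_1&=\{(y,\xi)\in X\times\R^k:(y,e'(\varphi y,\xi))\in\mathcal{D}\},\\
\mathcal{S}_2&=\{(x,\xi)\in C\times\R^l:(e(\psi x,\xi),x)\in\mathcal{D}\}.
\end{align*}
The coordinate $\xi$ is bounded on both sets. Since $\varphi$ and $\psi$ are Lipschitz, Lemma \ref{lem:frame} shows that both are bi-Lipschitz equivalent to $\mathcal{D}$. Replacing $\xi$ by $(1-t)\xi$ corresponds to replacing $x$ by $x^t$ in $\mathcal{S}_1$, and $y$ by $y^t$ in $\mathcal{S}_2$. In these coordinates, $\Phi$ and $d(\cdot,C_0)$ are Lipschitz for bounded $\xi$. So \eqref{eq:inward} implies \eqref{eq:star} for both sets, with a small fixed $r$. By Lemma \ref{lem:star}, we obtain bi-Lipschitz equivalences
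\[ X\times D^k\cong\mathcal{S}_1\cong\mathcal{D}\cong\mathcal{S}_2\cong C\times D^l. \qedhere\]
\end{proof}

\section{The Realization Theorem}

We use the model $\Hp^{m+1}=\{(p,t):p\in\R^m,\ t>0\}$. Let $\Lambda\subset\R^m\cup\{\infty\}$ be a compact set which contains $\infty$ and at least one other point, and put $\Lambda_0=\Lambda\setminus\{\infty\}$. Let $C_0$ be the closed convex hull of $\Lambda$ in $\Hp^{m+1}$, and let $C$ be its closed $1$-neighbourhood.

\begin{lemma}
\label{lem:graph}
There is a $1$-Lipschitz function $\eta:\R^m\to[0,\infty)$, with zero set $\Lambda_0$, such that $C=\{(p,t)\in\Hp^{m+1}:t\geq\eta(p)\}$.
\end{lemma}

\begin{proof}
A point of $C$ lies in the closed hyperbolic unit ball about some $(p_0,t_0)\in C_0$. We may write it as $(p_0,0)+b$ with $b\in B$, where $B$ is the closed hyperbolic unit ball about $(0,t_0)$. Since $\infty\in\Lambda$, the vertical ray above $(p_0,t_0)$ lies in $C_0$, so $(p_0,0)+(1+a)B\subset C$ for all $a\geq0$. The set $B$ is convex in the Euclidean sense, and so $b+aB\subset(1+a)B$. The union of the sets $aB$ is the cone $\{|p|\leq t\sinh1\}$. Thus $C$ is carried into itself by every translation by a vector $(p,t)$ with $|p|\leq t$. It follows that $\eta(p)=\inf\{t:(p,t)\in C\}$ is $1$-Lipschitz and that $C$ has the stated form.

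If $p\in\Lambda_0$, the vertical line over $p$ lies in $C_0$, so $\eta(p)=0$. If $\delta=\dist(p,\Lambda_0)>0$, then $C_0$ misses the open half-ball of radius $\delta$ about $(p,0)$, so $\eta(p)\geq\delta/\exp(1)$.
\end{proof}

Put $n=l+m$, write $\R^n=\R^m\times\R^l$, and regard $\Lambda$ as a subset of $\S^n=\R^n\cup\{\infty\}$. Let
\[ W=\big(\R^n\times[0,\infty)\big)\setminus\big(\Lambda_0\times\{0\}\big).\]
This is a manifold whose interior is a half-space and whose boundary is $\S^n\setminus\Lambda$. The {\it metric dilatation} of a homeomorphism $f$ at $z$ is the upper limit, as $r\to0$, of the ratio of $\sup\{d(f(z),f(w)):d(z,w)\leq r\}$ to $\inf\{d(f(z),f(w)):d(z,w)\geq r\}$.

\begin{lemma}
\label{lem:half}
There is a locally bi-Lipschitz homeomorphism from $C\times D^l$ onto $W$, with its Euclidean metric, whose metric dilatation is bounded.
\end{lemma}

\begin{proof}
Put $\eta^*(p,v)=\max\{\eta(p),|v|\}$ on $\R^m\times\R^l$. The map $((p,t),\xi)\mapsto(p,t\xi,t)$ takes $C\times D^l$ onto
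\[ C^*=\{(q,t)\in\Hp^{n+1}:t\geq\eta^*(q)\}.\]
With $v=t\xi$ we have $dv/t=d\xi+\xi\,dt/t$. So this map is locally bi-Lipschitz, with a uniform constant, for the hyperbolic metric on $C^*$, which is conformal to the Euclidean metric. The function $\eta^*$ is Lipschitz and vanishes exactly on $\Lambda_0$. Hence $(q,t)\mapsto(q,t-\eta^*(q))$ is a Euclidean bi-Lipschitz map of $C^*$ onto $W$. We take the composition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
By Theorem \ref{thm:neg}~(a), there is a quasi-isometry from $X$ onto a closed convex subset of some $\Hp^k$. Let $m\geq m_0:=k-1$, and regard this set as lying in $\Hp^{m+1}$. Its ideal boundary $\Lambda$ is homeomorphic to the ideal boundary $\S^{l-1}$ of $X$. We may assume that $\infty\in\Lambda$.

The convex hull $C_0$ of $\Lambda$ is contained in the convex set. Every point of $X$ lies on a complete geodesic, whose image stays at uniformly bounded distance from a geodesic with endpoints in $\Lambda$. So $C_0$ is coarsely dense in the convex set, and $X$ is quasi-isometric to $C$. Proposition \ref{prop:stable} and Lemma \ref{lem:half} now give a locally bi-Lipschitz homeomorphism
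\[ \Psi:X\times D^{m+1}\to W \]
with bounded metric dilatation. We choose the orientation of the source so that $\Psi$ preserves orientation. A homeomorphism of manifolds preserves interiors and boundaries. Thus $\Psi$ restricts to a quasiconformal map of the interior onto the half-space, and to a quasiconformal map of $X\times\S^m$ onto $\S^n\setminus\Lambda$.

The group $\Isom(X)\times O(m+1)$ acts isometrically on $X\times D^{m+1}$. If $g$ is an orientation-preserving element, then $\Psi g\Psi^{-1}$ is a $K$-quasiconformal self-map of the half-space, with $K$ independent of $g$. By (Q3), it extends to the closure in $\S^{n+1}$, and its boundary map is $K'$-quasiconformal. Continuous extensions are unique, so these extensions form a group, and they agree with $\Psi g\Psi^{-1}$ on $\S^n\setminus\Lambda$. A M\"obius map carries the half-space to the ball.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
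Pair each isometry of $X$ with the identity or with a fixed reflection in $O(m+1)$, according as it preserves or reverses orientation. This embeds $\Isom(X)$ in the group of Theorem \ref{thm:real}. The action on the dense open set $\S^n\setminus\Lambda$ is faithful and continuous. A sequence of $K'$-quasiconformal maps of $\S^n$ which converges there to a homeomorphism is equicontinuous on $\S^n$, so the action on $\S^n$ is continuous. For the last statement, take $X$ to be the symmetric space of the group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
The domain $\Omega$ is homogeneous under the conjugate of $X\times SO(m+1)$. It is homotopy equivalent to $\S^m$ with $1\leq m\leq n-2$, where $n=l+m$, so its complement has at least three points. If $X'\times\S^m$ is quasiconformally equivalent to $\Omega$, then $X$ and $X'$ are quasi-isometric by Theorem \ref{thm:class}~(b).

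Conversely, suppose that $X$ and $X'$ are quasi-isometric. Proposition \ref{prop:stable}, with $C=X'$, gives a bi-Lipschitz equivalence $X\times D^l\cong X'\times D^l$. Multiplying by $D^{m+1-l}$, we obtain one between $X\times D^{m+1}$ and $X'\times D^{m+1}$. Its restriction to the boundaries, composed with a reflection of $\S^m$ if necessary, is quasiconformal.
\end{proof}

\section{Examples}

Let $X$ be the complex hyperbolic plane. For all large $m$, Theorem \ref{thm:real} gives a topological $3$-sphere $\Lambda\subset\S^{m+4}$ whose complement is homogeneous under a quasiconformal action of $PU(2,1)\times SO(m+1)$ on the whole sphere. Since $X$ is not quasi-isometric to a real hyperbolic space, Theorem \ref{thm:class}~(b) shows that this domain is not quasiconformally equivalent to any domain in the M\"obius list. The group is also far from being a M\"obius group. A non-trivial continuous homomorphism from $PU(2,1)$ to a M\"obius group of any dimension would, by the Karpelevich-Mostow theorem, give a totally geodesic copy of $X$ in a real hyperbolic space, and there is none. The same remarks apply to the quaternionic hyperbolic spaces and the Cayley plane.

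The sphere factor cannot be dispensed with. Write a Heintze group as $N\rtimes_\alpha\R$, where $N$ is nilpotent and the eigenvalues of the derivation $\alpha$ have positive real parts. Let $p(X)$ be the trace of $\alpha$ divided by the least of these real parts. Pansu showed that the first reduced $L^p$-cohomology of $X$, and of any manifold of bounded geometry quasi-isometric to $X$, is non-zero exactly when $p>p(X)$, see \cite{Pan89,Pan07,CT11}. Together with Lemma \ref{lem:cohom}, this gives the following bound.

\begin{proposition}
\label{prop:bound}
In Theorem \ref{thm:class}, we have $\dim X+\dim F>p(X)$.
\end{proposition}

For the complex hyperbolic plane, $p(X)=4=\dim X$, so $F$ cannot be a point. For $X=\R^2\rtimes_\alpha\R$ with $\alpha=\operatorname{diag}(1,a)$ and $a\geq1$, we have $p(X)=1+a$. Thus $F$ can be a point only when $a<2$, which is the range of dimensions of planar snowflake curves in Tukia's construction. Letting $a\to\infty$ shows that $m_0$ in Theorem \ref{thm:real} cannot be bounded in terms of $\dim X$.

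\section{Open questions}

The following questions remain.

\begin{enumerate}[1.]
\item For a given Heintze group $X$, what is the least $m$ for which $X\times\S^m$ is quasiconformally equivalent to a domain? Proposition \ref{prop:bound} gives a lower bound. The proof of Theorem \ref{thm:real} shows that $m=k-1$ works whenever $X$ embeds quasi-isometrically in $\Hp^k$. We do not know the answer for the complex hyperbolic plane.
\item Does the Poincar\'e sphere $P$ occur in Theorem \ref{thm:class}? In the spherical join $\S^1*P$, the complement of the circle is conformally equivalent to $\Hp^2\times P$. So $P$ occurs if this double suspension is quasisymmetrically equivalent to $\S^5$. Whether it is so is a question from \cite{SS79,HS97}.
\item Is every homogeneous domain quasiconformally equivalent to one which is homogeneous under a quasiconformal group of the whole sphere? By Theorems \ref{thm:class} and \ref{thm:real}, the answer is yes when $F=\S^m$ and $m$ is large in terms of $X$.
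\end{enumerate}

\end{document}
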